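\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Nm}{\mathrm N}\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Positive-Proportion Non-vanishing of Rankin--Selberg Convolutions in Every Rank}
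\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_0$ be a unitary cuspidal representation of $\GL(m)$ over a number field, and suppose that $n\ge2$ and $2\le m\le n+1$. We prove that $L(\frac12,\pi\times\pi_0)\ne0$ for a positive proportion of the cuspidal representations $\pi$ of $\GL(n)$ that are spherical at infinity, ordered by analytic conductor. The result is unconditional, and the representations are counted without weights.
\end{abstract}

\maketitle

\section{Introduction}

An automorphic $L$-function should rarely vanish at the central point unless its functional equation forces it to. The usual unconditional evidence for this is a proof that a positive proportion of some family has non-zero central value. For Dirichlet $L$-functions such a theorem is due to Balasubramanian and Murty \cite{BaMu}, and Iwaniec and Sarnak \cite{IS} reached the proportion one third. For the convolution of a fixed modular form with forms of large prime level it is due to Kowalski, Michel and VanderKam \cite{KMV}. Much less is known about convolutions over other fields or in higher rank. For two Hilbert modular forms of the same weight $k$, Hamieh and Tanabe \cite{HT}, improving on \cite{LM}, found $\gg k/(\log k)^c$ non-zero values in a family of size about $k$. They also observed that a power is lost when one of the forms is held fixed. In this paper we obtain a positive proportion with one form fixed, over every number field and in every rank.

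Let $F$ be a number field. The cuspidal representations $\pi$ of $\GL_n(\A_F)$ that we count are unitary, with central character trivial on the diagonally embedded $\R_{>0}$. Let $\mathfrak F_n(Q)$ be the set of those that are spherical at the archimedean places and have analytic conductor at most $Q$. Brumley and Mili\'cevi\'c \cite[Theorems 1.2 and 1.3]{BrMi} showed that $\#\mathfrak F_n(Q)\asymp Q^{n+1}$.

\begin{thm}\label{thm:main}
Let $n\ge2$ and $2\le m\le n+1$, and let $\pi_0$ be any unitary cuspidal representation of $\GL_m(\A_F)$. Then
\[
\#\left\{\pi\in\mathfrak F_n(Q):L\left(\tfrac12,\pi\times\pi_0\right)\ne0\right\}\gg_{F,n,\pi_0}Q^{n+1},\qquad\text{as }Q\to\infty .
\]
\end{thm}

Nothing is assumed about the ramification or temperedness of $\pi_0$, or about Landau--Siegel zeros. Twisting $\pi_0$ by $|\det|^{it}$ gives the same statement at any point of the critical line.

We prove the theorem one level at a time. Fix a finite place $v_0$ and a unitary supercuspidal representation $\tau$ of $\GL_n(F_{v_0})$. Let $S$ consist of $v_0$, the archimedean places, the places above $2$, and the places where $F/\Q$ or $\pi_0$ ramifies. For an ideal $\fq$ prime to $S$, let $\cF(\fq)$ be the set of cuspidal $\pi$ such that
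\begin{itemize}
\item $\pi_{v_0}$ is an unramified twist of $\tau$;
\item for $\fp\mid\fq$, both $\pi_\fp$ and its central character have conductor $\fq\cO_\fp$;
\item $\pi$ is spherical at every other place.
\end{itemize}
Let $\nu_\pi-1$ be the largest modulus of a coordinate of the infinitesimal character of $\pi_\infty$. Finally, fix $\kappa\ge1$, and call $\fq$ \emph{admissible} if it is prime to $S$ and $\sum_{\fp\mid\fq}1/\log\Nm\fp\le\kappa$. Powers of primes outside $S$ are admissible.

\begin{thm}\label{thm:level}
There are $c,T>0$, independent of $\fq$, such that
\[
\#\left\{\pi\in\cF(\fq):\nu_\pi\le T,\ L\left(\tfrac12,\pi\times\pi_0\right)\ne0\right\}\ge c\,(\Nm\fq)^n
\]
holds for the following ideals. If $m\le n$, it holds for every admissible $\fq$ of large norm. If $m=n+1$, it holds for all squarefree admissible $\fq$, with $O(Q^{9/10})$ exceptions of norm at most $Q$.
\end{thm}

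As far as we know, no positive proportion was previously available for $\GL(n)\times\GL(m)$ with $m,n\ge2$ and $(m,n)\ne(2,2)$. In low rank, besides the papers above, see \cite{BFKMMS} for $\GL(2)\times\GL(1)$, \cite{WX} for $\GL(2)\times\GL(2)$ with an average over the weight, and \cite{HLX,WS} for standard $L$-functions on $\GL(3)$. In general rank the closest work concerns moments without a mollifier. Blomer \cite{B1} bounded a second moment for $\GL(n)\times\GL(n)$ by the period method later used in \cite{HT}. Asymptotic formulas were found by Jana \cite{Jana} and by Dobrowolski, Jana and Nunes \cite{DJN} for $m=n$, and by Jana and Nunes \cite{JN2} for $m=n-1$. For convolutions of adjacent ranks, \cite{JN1,JN2} produce infinitely many representations with two non-zero central values, and Yang \cite{Yang} does so for a number of representations that is a small power of the size of the family.

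Our proof uses mollified first and second moments. We realize each Dirichlet polynomial as a Poincar\'e series and sum first over the mirabolic subgroup, as in the converse theorem \cite{CPS}. What remains is a sum over the vectors of a lattice in one residue class modulo $\fq$. Off-diagonal terms can therefore come only from lattices with a very short vector. For short polynomials there are none; this is a version of the vanishing of Kloosterman terms used in \cite{B2}. The main point is that, for partial sums of $L(\frac12,\pi\times\pi_0)$, the cuspidality of $\pi_0$ controls these lattices well beyond the square root of the conductor. The harmonic weights are removed at the end. For $\GL(2)$ this is done in \cite{KM} with a large sieve for symmetric squares. We use instead the positivity of the coefficients of $L(s,\pi\times\tilde\pi)$.

The average over central characters is essential here, and the constant $c$ is not computed. Our results are in the conductor aspect, and they do not sharpen the count of \cite{HT} in a single weight. We also do not treat $m\ge n+2$.

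\section{Notations and Preliminaries}

Implied constants may depend on $F,n,\pi_0,\tau,\kappa,\epsilon$ and on the auxiliary data fixed below. Put $d=[F:\Q]$ and $\A=\A_F$. The ideals $\fa,\fd,\fp$ are integral and prime to $S$, and $\fp$ is prime. We let $Q$ be large, let $\fq$ be admissible with $Q<\Nm\fq\le2Q$, and put
\[
\cL=\log Q,\qquad H=Q^\delta,
\]
where $\delta>0$ is sufficiently small in terms of $n$. Sums over $\pi$ run over $\cF(\fq)$.

\subsection{Groups and heights}
Let $N_r\subset P_r\subset\GL_r$ be the upper unipotent and mirabolic subgroups. We embed $\GL_r$ in larger linear groups by $h\mapsto\diag(h,1)$. Write $G,P,N$ for $\GL_n,P_n,N_n$, and put $\e=(0,\dots,0,1)\in F^n$. The map $\gamma\mapsto\e\gamma$ identifies $P(F)\backslash G(F)$ with $F^n\setminus\{0\}$. Let $Z_+\cong\R_{>0}$ be the positive scalars in $G(F_\infty)$, and put $[G]=Z_+G(F)\backslash G(\A)$. We write $g=g_Sg^S$ for the components inside and outside $S$, and set
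\[
K^S=\prod_{\fp}G(\cO_\fp),\qquad K_\fq=\prod_{\fp\mid\fq}G(\cO_\fp),\qquad K_1(\fq)=\{k\in K^S:\e k\equiv\e\bmod\fq\}.
\]
The groups $G(\cO_\fp)$, $N(\cO_\fp)$ and the quotient $N(F)\backslash N(\A)$ have volume one, and $\Delta=\vol K_1(\fq)$. The standard character of $\A/F$, and the generic characters it defines, are denoted by $\psi$.

For a row vector $x\in\A^r$ put $\|x\|=\prod_v\max_i|x_i|_v$. For $g\in\GL_r(\A)$ define $\|g\|$ in the same way from the entries of $g$ and $g^{-1}$, and put
\[
\ell(g)=\min_{\xi\in F^r\setminus\{0\}}\|\xi g\|,\qquad \ell_0(g)=\ell(g)|\det g|^{-1/r}.
\]
Minkowski's theorem and Siegel's mean value theorem give
\begin{equation}\label{eq:siegel}
\ell_0(g)\ll1,\qquad \vol\{g\in[G]:\ell_0(g)\le t\}\ll t^n .
\end{equation}
A smooth cusp form $\phi$ with unitary central character decays rapidly, that is,
\begin{equation}\label{eq:decay}
\phi(g)\ll_A\ell_0(g)^A\qquad(A\ge0),
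\end{equation}
where the implied constant is a continuous seminorm of $\phi$. There are $Y^{O(1)}$ elements $\gamma\in G(F)$ with $\|\gamma\|\le Y$, for $Y\ge2$. For the last two facts see \cite[\S I.2]{MW}.

\subsection{Dirichlet polynomials}
Attach to each $\fp$ variables $\alpha_\fp=(\alpha_{\fp,1},\dots,\alpha_{\fp,n})$, with elementary symmetric polynomials $e_j(\alpha_\fp)$. Let $\cR$ be the algebra generated by all the $e_j(\alpha_\fp)$ and by $e_n(\alpha_\fp)^{-1}$ for $\fp\nmid\fq$. It has a basis of products of Schur functions $s_\lambda=\prod_\fp s_{\lambda_\fp}(\alpha_\fp)$, with $\lambda_\fp\in\mathbb Z^n$ dominant. This basis is orthonormal when the $\alpha_\fp$ are the eigenvalues of independent Haar-random unitary matrices, and we give $\cR$ that inner product. Put $\Nm\lambda=\prod\Nm\fp^{|\lambda_\fp|}$. We call $D\in\cR$ a \emph{polynomial of length at most $Y$} if it involves only tuples of partitions with $\Nm\lambda\le Y$. For $\pi\in\cF(\fq)$ we define $D(\pi)$ by substituting for $\alpha_\fp$ the inverse roots of $L(s,\pi_\fp)^{-1}$, padded with zeros when $\fp\mid\fq$. These have modulus at most $\Nm\fp^{1/2}$ by \cite{JS}.

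Let $\beta_\fp$ be the Satake parameter of $\pi_0$. Define $b(\fa),b^*(\fa)\in\cR$ by
\[
\sum_\fa\frac{b(\fa)}{\Nm\fa^s}=\prod_\fp\prod_{i,j}\left(1-\frac{\alpha_{\fp,i}\beta_{\fp,j}}{\Nm\fp^s}\right)^{-1}=\left(\sum_\fa\frac{b^*(\fa)}{\Nm\fa^s}\right)^{-1}.
\]
Cauchy's identity gives $b(\fp^k)=\sum_{|\lambda|=k}s_\lambda(\beta_\fp)s_\lambda(\alpha_\fp)$, the sum being over partitions with at most $\min(m,n)$ parts. With $\eta=1/(m^2+1)$ we have
\begin{equation}\label{eq:beta}
|\beta_{\fp,j}|\le\Nm\fp^{1/2-\eta},\qquad \sum_{\Nm\fp^k\le x}\frac{|\tr\beta_\fp^k|^2\log\Nm\fp}{\Nm\fp^k}\ll\log x\quad(x\ge2).
\end{equation}
The first bound is from \cite{LRS}. The second follows by evaluating at $1+1/\log x$ the logarithmic derivative of $L^S(s,\pi_0\times\tilde\pi_0)$, which has a simple pole at $1$ \cite{JS}.

For smooth $f$ supported in $[-1,m+1]$, and smooth $V$ supported in $[\frac12,2]$, put
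\[
A_f=\sum_\fa\frac{b(\fa)}{\sqrt{\Nm\fa}}f\left(\frac{\log\Nm\fa}{\cL}\right),\qquad
D_X=\sum_\fa\frac{b(\fa)}{\sqrt{\Nm\fa}}V\left(\frac{\Nm\fa}{X}\right).
\]
A dyadic partition of unity writes $A_f$ as a sum of $O(\cL)$ pieces $D_X$ with $X\ge1$ and $\|V\|_{C^r}\ll_r\|f\|_{C^r}$. For bounded $f$, Cauchy's identity gives $\|A_f\|^2\ll L^S(1+1/\cL,\pi_0\times\tilde\pi_0)\ll\cL$. The same bound holds for any subsum of the pieces.

Our mollifier is
\[
M=\sum_{(\fd,\fq)=1}\frac{b^*(\fd)}{\sqrt{\Nm\fd}}f_0\left(\frac{\log\Nm\fd}{\cL}\right).
\]
Here $f_0$ is smooth and supported in $[-\theta,\theta]$, with $0\le f_0\le f_0(0)=1$, and $\theta\in(0,\delta)$ is sufficiently small in terms of $\delta$ and $n$.

\subsection{Whittaker functions}
Let $\delta_n$ be the modular character of the Borel subgroup, and let $\varpi^\lambda\in G(\A^S)$ be diagonal with valuations $\lambda$. For $D\in\cR$ define a function on $G(\A^S)$ by
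\[
w_D(u\varpi^\lambda k)=\psi(u)\delta_n^{1/2}(\varpi^\lambda)\langle D,s_\lambda\rangle\qquad(u\in N(\A^S),\ k\in K^S),
\]
with the value zero if $\lambda$ is not dominant. The map $D\mapsto w_D$ is an isometry into $L^2(N(\A^S)\backslash G(\A^S),\psi)$. We shall use the formula of Shintani \cite{Sh}, extended to newvectors \cite{JPSS} by Miyauchi \cite{Mi}. It says that the normalized Whittaker newvector of $\pi^S$ takes the value $\delta_n^{1/2}(\varpi^\lambda)s_\lambda(\pi)$ at $\varpi^\lambda$, if $\lambda$ is dominant and $\lambda_\fp$ has last entry zero for each $\fp\mid\fq$. Pairing with spherical Whittaker functions shows that
\[
w_{e_j(\alpha_\fp)D}(g)=\Nm\fp^{-j(n-j)/2}\sum_xw_D(gx),
\]
where $x$ runs over the cosets in $G(\cO_\fp)\diag(\varpi_\fp^{-1}I_j,I_{n-j})G(\cO_\fp)/G(\cO_\fp)$.

Call $B\in\cR$ \emph{$Y$-short} if there is an identity
\begin{equation}\label{eq:short}
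w_{BD}(g)=\sum_ih_iw_D(gx_i)\quad(D\in\cR),\qquad\text{with }\sum_i|h_i|\le Y,\quad\|x_i\|\le Y,
\end{equation}
where the $x_i\in G(\A^S)$ have trivial components at $\fq$. This implies $\|BD\|\le Y\|D\|$. For $\fp\nmid\fq$ the elements $e_j(\alpha_\fp)$ and $e_n(\alpha_\fp)^{-1}$ are $\Nm\fp^{O_n(1)}$-short. The product of a $Y$-short and a $Y'$-short element is $YY'$-short. Hence $b^*(\fd)$ is $\Nm\fd^{O_n(1)}$-short when $(\fd,\fq)=1$. As $\theta$ is small, $M$ and each $b^*(\fd)$ occurring in it are $H$-short polynomials of length at most $H$. Also $M$ has at most $H$ terms, and $|M(\pi)|\le H$.

Let $W_0$ be the normalized spherical Whittaker function of $\pi_0^S$. Consider the smooth functions $J$ on $P_m(F_S)$ that transform by $\psi$ under $N_m(F_S)$, are supported in a fixed set compact modulo $N_m(F_S)$, and are invariant under a fixed open subgroup at the finite places.

\begin{prop}[Gelfand--Kazhdan \cite{GK}, Jacquet \cite{J}, Kemarsky \cite{Kem}]\label{prop:kir}
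There is a continuous linear map $J\mapsto\phi_J$ to smooth cusp forms in $\pi_0$, of a fixed level and spherical outside $S$, whose Whittaker functions satisfy
\[
W_{\phi_J}(pg)=J(p)W_0(g)\qquad(p\in P_m(F_S),\ g\in\GL_m(\A^S)).
\]
\end{prop}

The cited papers show that each local Kirillov model contains the smooth functions of compact support modulo $N_m$. At the archimedean places this inclusion is continuous by the closed graph theorem, so it passes to the completed tensor product.

\subsection{The functional equation}
Put $L_\pi(s)=L^S(\frac12+s,\pi\times\pi_0)$, which equals $\sum_\fa b(\fa)(\pi)\Nm\fa^{-1/2-s}$ for $\Re s\ge2$. If $L_\pi(0)\ne0$ then $L(\frac12,\pi\times\pi_0)\neq0$. Since $\pi$ ramifies at $\fq$ and $\pi_0$ does not, $L_\pi$ is entire. It has polynomial growth in vertical strips, and
\begin{equation}\label{eq:fe}
L_\pi(-s)=\varepsilon_\pi C_\pi^s\,\cG_\pi(s)\overline{L_\pi(\bar s)},\qquad|\varepsilon_\pi|=1,\quad C_\pi\asymp Q^m;
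\end{equation}
see \cite{Cog,GS}. The factor $\cG_\pi$ comes from the places in $S$. It is a product of boundedly many terms $(1-\bar z\Nm v^s)/(1-z\Nm v^{-s})$ with $|z|\le\Nm v^{1/2}$, and terms $\Gamma_\R(z+s)/\Gamma_\R(\bar z-s)$ with $\Re z\ge-\frac12$ and $z\ll\nu_\pi$. Using $2\pi\Gamma_\R(s+2)=s\Gamma_\R(s)$ we can write
\begin{equation}\label{eq:gamma}
\cG_\pi(s)=\cG^0_\pi(s)\prod_l\frac{\overline{l(-\bar s)}}{l(s)},\qquad l(s)=1-z\Nm v^{-s}\ \text{ or }\ l(s)=z+s.
\end{equation}
By Stirling's formula, $\cG_\pi^0(s)$ is holomorphic and $\ll(\nu_\pi+|s|)^{mnd\Re s}$ for $0\le\Re s\ll1$.

For $h\in C_c^\infty(\R)$ we put $\tilde h(s)=\int h(x)Q^{sx}dx$, so that
\[
\tilde h(s)\ll_A(1+\cL|s|)^{-A}\max_{x\in\supp h}Q^{x\Re s}.
\]
We call a quantity \emph{negligible} if it is $O_A(Q^{-A}\nu_\pi^{O_A(1)})$ for every $A$.

\subsection{Poincar\'e series}
Fix a function $W_S\in C_c^\infty(Z_+N(F_S)\backslash G(F_S),\psi)$ of $L^2$-norm one, which is a product of two factors. The factor away from $v_0$ is right invariant under the standard maximal compact subgroup. The factor at $v_0$ is a Whittaker function of $\tilde\tau$, non-zero at $1$, multiplied by the indicator function of $G^0=\{g\in G(F_{v_0}):|\det g|=1\}$. It has compact support modulo $N(F_{v_0})$ because $\tau$ is supercuspidal.

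Let $\chi(g)$ be $1$ if $\e g_\fp\equiv\e\bmod\fq\cO_\fp$ for all $\fp\mid\fq$, and $0$ otherwise. Put $\cW_D=W_S\otimes w_D$, and define the locally finite sums
\[
\Theta_D(g)=\sum_{\gamma\in N(F)\backslash P(F)}\cW_D(\gamma g),\qquad
\cP_D(g)=\sum_{\gamma\in P(F)\backslash G(F)}\Theta_D(\gamma g)\chi(\gamma g).
\]
The function $\cP_D$ is smooth and compactly supported on $[G]$. Let $\cP_D^*$ be its projection to the space on which the centre of $K_\fq$ acts by primitive characters modulo $\fq$. It is obtained by replacing $\chi$ with a function $\chi^*$ of modulus at most one. This function vanishes unless $\e g\equiv a\e\bmod\fq$ for a unit $a$, and in that case
\begin{equation}\label{eq:chistar}
\chi^*(g)=\sum_{\fd\mid\fq,\ a\equiv1\bmod\fd}\mu(\fq/\fd)\frac{\varphi(\fd)}{\varphi(\fq)}.
\end{equation}
Its value $\vartheta$ at $a=1$ is the proportion of primitive characters. We have $\vartheta\gg1$, because $\fq$ is odd and admissible.

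Let $\cP_D^\pi$ be the projection of $\cP_D$ to $\tilde\pi$. We define the \emph{harmonic weight} by
\[
\omega_\pi=\Delta^{-1}\|\cP_1^\pi\|^2.
\]

\begin{lemma}\label{lem:spec}
For $D\in\cR$ we have
\[
\sum_\pi\omega_\pi D(\pi)=\Delta^{-1}\langle\cP_D^*,\cP_1\rangle,\qquad\sum_\pi\omega_\pi|D(\pi)|^2\le\Delta^{-1}\|\cP_D\|^2 .
\]
\end{lemma}

\begin{proof}
Under $G(F_{v_0})$ the function $\cP_D$ generates a subquotient of $\tilde\tau\otimes C_c(G(F_{v_0})/G^0)$. The proper Jacquet modules of this representation vanish, and its irreducible subquotients are unramified twists of $\tilde\tau$. So $\cP_D$ is cuspidal. It is also $K_1(\fq)$-invariant, and the conductor of a representation is divisible by that of its central character. Hence $\cP_D^*=\sum_{\pi\in\cF(\fq)}\cP_D^\pi$.

Let $\phi\in\tilde\pi$ be $K_1(\fq)$-invariant. Then $W_\phi(g)$ is $W_\phi(g_S)$ times the newvector evaluated at $g^S$. We have $\chi(u\varpi^\lambda k)=1$ exactly when $k\in K_1(\fq)$ and $\lambda_\fp$ has last entry zero for all $\fp\mid\fq$. For the other $\lambda$ occurring in $D$ we have $s_\lambda(\pi)=0$. Unfolding therefore gives
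\begin{equation}\label{eq:unfold}
\langle\cP_D,\phi\rangle=\Delta\,D(\pi)\int_{Z_+N(F_S)\backslash G(F_S)}W_S\overline{W_\phi}.
\end{equation}
Thus $\cP_D^\pi=D(\pi)\cP_1^\pi$, and both claims follow.
\end{proof}

Integrating over the columns of $N$ one at a time, starting with the last, removes every term of $\Theta_D$ except $\gamma=1$. This gives the first of the identities
\begin{equation}\label{eq:parseval}
\int_{N(F)\backslash N(\A)}\Theta_D(ug)\overline{\psi(u)}\,du=\cW_D(g),\qquad\int_{Z_+P(F)\backslash G(\A)}|\Theta_D|^2=\|D\|^2,
\end{equation}
and the second follows from it by unfolding.

Call $g$ \emph{normalized} if the archimedean part of $\|\e g\|$ is $1$. Put $\rho(g)=\ell(g)$ for normalized $g$, and extend $\rho$ to be $Z_+$-invariant. It is then left $P(F)$-invariant, and $\rho(gx)\le\|x\|\rho(g)$ for $x\in G(\A^S)$. There is a fixed compact set $\Omega\subset G(F_S)$ such that every normalized $g\in\supp\cW_D$ has the form
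\begin{equation}\label{eq:supp}
g=u\varpi^\lambda k,\qquad u\in N(\A),\quad k\in\Omega K^S,\quad\langle D,s_\lambda\rangle\ne0 .
\end{equation}
So if $D$ is a polynomial of length at most $Y$, every normalized $g\in\supp\Theta_D$ satisfies
\begin{equation}\label{eq:supp2}
\e g_S\in\e\Omega,\qquad\e g^S\text{ is integral},\qquad|\det g|\gg1/Y.
\end{equation}
Let $\cP_D^\flat(g)$ be the part of the sum $\cP_D(g)$ with $\rho(\gamma g)\ge H^3/Q$.

\begin{lemma}\label{lem:flat}
If $D$ is the product of an $H$-short element and a polynomial, then $\|\cP_D^\flat\|^2\le\Delta\|D\|^2$. Moreover, for every $H$-short $B$ and every $A\ge0$,
\begin{equation}\label{eq:shortsieve}
\sum_\pi\omega_\pi|B(\pi)|^2\le\|B\|^2,\qquad\sum_\pi\omega_\pi\nu_\pi^A\ll_A1 .
\end{equation}
\end{lemma}

\begin{proof}
We claim that $\cP_D^\flat(g)$ has at most one non-zero term. If it has two, we may assume that they belong to $1$ and to some $\gamma\notin P(F)$, that $g$ is normalized, and that the archimedean part of $\|\e\gamma g\|$ is at most $1$. Put $\xi=\e\gamma-\e\ne0$. By \eqref{eq:short} and \eqref{eq:supp2}, the places in $S$ contribute $O(1)$ to $\|\xi g\|$, and the primes $\fp\nmid\fq$ contribute at most $H^2$. Since $\chi(g)=\chi(\gamma g)=1$, the primes dividing $\fq$ contribute at most $1/\Nm\fq$. So $\rho(g)\ll H^2/Q$, a contradiction.

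It follows that $\|\cP_D^\flat\|^2\le\int|\Theta_D|^2\chi$. The function $\Theta_D$ is right $K_\fq$-invariant, and the average of $\chi$ over $K_\fq$ is at most $\Delta$. The first assertion now follows from \eqref{eq:parseval}.

We have $\rho\asymp1$ on $\supp\Theta_1$, and hence $\rho\gg1/H$ on $\supp\Theta_B$. So $\cP_B=\cP_B^\flat$, and Lemma~\ref{lem:spec} gives the first bound in \eqref{eq:shortsieve}. Now take $B=1$ and replace $W_S$ by $\mathsf zW_S$, where $\mathsf z$ lies in the centre of the enveloping algebra. The same argument bounds the weighted mean square of the eigenvalue of $\mathsf z$ by $O_{\mathsf z}(1)$. Taking for $\mathsf z$ the powers of the elementary symmetric functions of the infinitesimal character gives the second bound.
\end{proof}

\section{Proof of the main theorem}

The two theorems follow from estimates for the mollified moments, together with an upper bound for most of the harmonic weights.

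\begin{prop}\label{prop:main}
As $Q\to\infty$ we have
\begin{equation}\label{eq:first}
\sum_\pi\omega_\pi L_\pi(0)M(\pi)=\vartheta+o(1).
\end{equation}
This holds for all admissible $\fq$ with $Q<\Nm\fq\le2Q$ if $m\le n$, and for all but $O(Q^{9/10})$ of the squarefree ones if $m=n+1$. For all admissible $\fq$ in this range we have
\begin{equation}\label{eq:second}
\sum_\pi\omega_\pi|L_\pi(0)M(\pi)|^2\ll1 .
\end{equation}
\end{prop}

\begin{lemma}\label{lem:weights}
For each $c_0>0$ there are $T$ and $C_0$ such that, for large $Q$, the $\pi\in\cF(\fq)$ with $\nu_\pi>T$ or $\omega_\pi>C_0Q^{-n}$ have total weight at most $c_0$.
\end{lemma}

We prove \eqref{eq:first} in Section~\ref{sec:first}, \eqref{eq:second} in Section~\ref{sec:second}, and Lemma~\ref{lem:weights} in Section~\ref{sec:weights}. Granting them, let $\fq$ satisfy \eqref{eq:first}. The Cauchy--Schwarz inequality gives
\[
\sum_{L_\pi(0)\ne0}\omega_\pi\ge2c_0
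\]
for a constant $c_0>0$. Discard the representations described in Lemma~\ref{lem:weights}. Those that remain have total weight at least $c_0$, and each has weight at most $C_0Q^{-n}$. So there are at least $c_0Q^n/C_0$ of them. This proves Theorem~\ref{thm:level}.

There are $\gg Q$ squarefree $\fq$ prime to $S$ with $Q<\Nm\fq\le2Q$, and
\[
\sum_{\Nm\fq\le2Q}\sum_{\fp\mid\fq}\frac1{\log\Nm\fp}\ll Q\sum_\fp\frac1{\Nm\fp\log\Nm\fp}\ll Q .
\]
So $\gg Q$ of them are admissible if $\kappa$ is large enough. The sets $\cF(\fq)$ are disjoint, and their members with $\nu_\pi\le T$ have analytic conductor $O(Q)$. Summing over $\fq$ proves Theorem~\ref{thm:main}.

\section{First Moment}\label{sec:first}

We begin with the estimates that use the automorphy of $\pi_0$. For $m\le n$ let $P'=P_mN$, a subgroup of $P$, and put
\[
\Phi_D(g)=\sum_{\gamma\in N(F)\backslash P'(F)}\cW_D(\gamma g)=\sum_{\gamma\in N_m(F)\backslash P_m(F)}\cW_D(\gamma g).
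\]
When $m=n$ we have $\Phi_D=\Theta_D$.

\begin{lemma}\label{lem:cusp}
Let $D=D_X$ with $X\ge1$, and let $g\in G(\A)$.
\begin{enumerate}
\item If $m\le n$, then $\Phi_D(g)\ll_AX^{-1/2}\big(X^{1/m}\rho(g)\big)^A$ for every $A\ge0$.
\item If $m=n+1$, then $\big(\int_{K_\fq}|\cP_D(gk)|^2dk\big)^{1/2}\ll\Delta^{1/2}$.
\item If $m=n+1$ and $\fq$ is squarefree, then $\cP_D^*(g)\ll Q^{-1/2+\epsilon}(1+Q^{n+1}/X)^{1/2}$.
\end{enumerate}
Each implied constant is $O(\|V\|_{C^r})$ for some $r$, which in \textup{(1)} depends on $A$.
\end{lemma}

This is proved in Section~\ref{sec:cusp}. The next lemma applies to arbitrary coefficients. Put
\[
\cE_\fq(D)=\sum_\pi\omega_\pi D(\pi)-\vartheta\langle D,1\rangle .
\]

\begin{lemma}\label{lem:error}
Let $D$ be a polynomial of length at most $Y$, where $1\le Y\le Q^{m+1}$. Put $R=Y^{1/n}$ and $\Sigma=Q^{\epsilon}(R/Q)(1+R/Q)^{n-1}$. Then
\[
\cE_\fq(D)\ll\Sigma\sup|\Theta_D|,\qquad\cE_\fq(D)\ll\Sigma^{1/2}\|D\|,\qquad\sum_\fq|\cE_\fq(D)|\ll Q^{1/2+\epsilon}\Sigma^{1/2}\|D\| .
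\]
In the last sum $Q<\Nm\fq\le2Q$, and $D$ is independent of $\fq$.
\end{lemma}

\begin{proof}
Unfolding $\cP_1$ in Lemma~\ref{lem:spec} gives
\[
\sum_\pi\omega_\pi D(\pi)=\Delta^{-1}\int_{Z_+N(F)\backslash G(\A)}\overline{\cW_1(g)}\chi(g)\sum_{\gamma\in P(F)\backslash G(F)}\Theta_D(\gamma g)\chi^*(\gamma g)\,dg .
\]
By \eqref{eq:parseval} the term $\gamma=1$ equals $\vartheta\langle D,1\rangle$. The integrand is right $K_1(\fq)$-invariant. By strong approximation for $N$, it is supported in $Z_+N(F)\,\mathcal CK_1(\fq)$ for a fixed compact set $\mathcal C\subset G(F_S)$, which we thicken along $Z_+$. Therefore
\begin{equation}\label{eq:off}
\cE_\fq(D)\ll\int_{\mathcal C}\sum_{\gamma\ne1}|\Theta_D(\gamma g)|\,|\chi^*(\gamma)|\,dg,\qquad\text{while}\qquad\int_{\mathcal C}\sum_\gamma|\Theta_D(\gamma g)|^2dg\ll\|D\|^2 .
\end{equation}
The second bound follows from \eqref{eq:parseval}, since $\mathcal CK^S$ is a fixed compact set.

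Put $\xi=\e\gamma-\e$. By \eqref{eq:supp2}, a term can be non-zero only if the coordinates of $\xi$ lie in a fixed fractional ideal $\fc$ supported on $S$ and have all their conjugates $O(R^{1/d})$. We restrict to these $\gamma$ from now on. The term $\fd$ of \eqref{eq:chistar} further requires $\xi_1,\dots,\xi_{n-1}\in\fc\fq$ and $\xi_n\in\fc\fd$. The ideal $\fc\fd$ has $O(R/\Nm\fd)$ non-zero elements of this size, and similarly for $\fc\fq$. Hence
\[
\sum_{\gamma\ne1}|\chi^*(\gamma)|\ll\sum_{\fd\mid\fq}\frac{\varphi(\fd)}{\varphi(\fq)}\frac R{\Nm\fd}\left(1+\frac RQ\right)^{n-1}\ll\Sigma .
\]
This gives the first bound. It gives the second by Cauchy--Schwarz, as $|\chi^*|\le1$.

For fixed $\gamma\ne1$ we have $\sum_\fq|\chi^*(\gamma)|\ll Q^\epsilon$. Indeed, if $\xi_j\ne0$ for some $j<n$, then $\fq$ divides $\xi_j\fc^{-1}$. Otherwise $\fd$ divides $\xi_n\fc^{-1}\ne0$, and for each such $\fd$ the sum of $\varphi(\fd)/\varphi(\fq)$ over its multiples $\fq$ is $O(Q^\epsilon)$. Thus $\sum_{\gamma\ne1}(\sum_\fq|\chi^*(\gamma)|)^2\ll Q^{1+\epsilon}\Sigma$. Since $\Theta_D$ does not depend on $\fq$, the third bound follows from \eqref{eq:off} by Cauchy--Schwarz.
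\end{proof}

We can now prove \eqref{eq:first}. Let $f_1$ be smooth, supported in $[-1,m+\delta]$, and equal to $1$ on $[0,m+\delta/2]$. Let $h$ equal $-f_1'$ on $(0,\infty)$ and $0$ elsewhere. Then
\[
A_{f_1}(\pi)=\frac1{2\pi i}\int_{(2)}L_\pi(s)\tilde h(s)\frac{ds}s .
\]
Move the contour far to the left and apply \eqref{eq:fe}. This shows that $L_\pi(0)-A_{f_1}(\pi)$ is negligible, so by \eqref{eq:shortsieve} it contributes $o(1)$ to \eqref{eq:first}. The polynomial $MA_{f_1}$ has length at most $Q^{m+2\delta}$ and constant term $1$. It remains to show that $\cE_\fq(MA_{f_1})=o(1)$.

If $m<n$, then $R/Q\le Q^{-(1-2\delta)/n}$ and $\|MA_{f_1}\|\ll H\cL^{1/2}$. The second bound of Lemma~\ref{lem:error} suffices.

If $m=n$, consider one dyadic piece $MD_X$. Lemma~\ref{lem:cusp}(1) with $A=0$ gives $\Theta_{MD_X}\ll HX^{-1/2}$. We may take $R=(2XH)^{1/n}$, which is both $O(X^{1/2}H)$ and $O(QH^{2/n})$. The first bound of Lemma~\ref{lem:error} gives $\cE_\fq(MD_X)\ll H^4Q^{-1+\epsilon}$.

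Finally, let $m=n+1$ and let $\fq$ be squarefree. The $L^1$-norm of $\cP_1$ is $O(\Delta)$. So for $X>Q^{n+1/2}$, Lemmas~\ref{lem:spec} and~\ref{lem:cusp}(3) give
\[
\cE_\fq(MD_X)\ll H\sup|\cP_{D_X}^*|\ll HQ^{-1/4+\epsilon}.
\]
Let $A'$ be the sum of the remaining pieces. Each polynomial $b^*(\fd)A'$ with $\Nm\fd\le Q^\theta$ is independent of $\fq$, has norm $O(HQ^\epsilon)$, and has $\Sigma\ll HQ^{1/2+\epsilon}$. The third bound of Lemma~\ref{lem:error} gives
\[
\sum_\fq|\cE_\fq(MA')|\ll H^3Q^{3/4+\epsilon}\ll Q^{4/5}.
\]
Thus $|\cE_\fq(MA')|\le Q^{-1/10}$ for all but $O(Q^{9/10})$ ideals $\fq$, and \eqref{eq:first} is proved.

\section{Proof of Lemma~\ref{lem:cusp}}\label{sec:cusp}

In each part we identify the sum in question with values of cusp forms in $\pi_0$. The dependence on $V$ follows from the continuity in Proposition~\ref{prop:kir} and \eqref{eq:decay}.

\subsection*{Part (1)}
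Both sides are left invariant under $Z_+P'(F)$, so we may assume that $g$ is as in \eqref{eq:supp}. The partitions in $\lambda$ have at most $m$ parts. Hence
\[
g=u'hk,\qquad h\in\GL_m(\A),\quad h_S\in N_m(F_S),\quad\tfrac12\le X|\det h|\le2,
\]
where the last row of $h^S$ is integral, and $u'\in N(\A)$ has the identity as its upper left $m\times m$ block. Conjugation by $P_m$ does not change $\psi(u')$.

If $y\in\GL_m(\A^S)$ has integral last row, the formulas of Shintani and Cauchy give
\[
w_D(y)=W_0(y)|\det y|^{a}\,V\left(\frac1{X|\det y|}\right),\qquad a=\frac{n-m+1}2 .
\]
Apply this to $y=\gamma h^S$ with $\gamma\in P_m(F)$. By the product formula, $|\det y|=|\det h|/|\det\gamma h_S|_S$. So
\[
\cW_D(\gamma g)=\psi(u')|\det h|^{a}J(\gamma h_S)W_0(\gamma h^S),\qquad J(p)=W_S(pk_S)|\det p|^{-a}\,V\left(\frac{|\det p|}{X|\det h|}\right).
\]
The function $J$ on $P_m(F_S)$ is supported in $N(F_S)\Omega\Omega^{-1}$. As $g$ and $X$ vary, it stays in a bounded subset of a space to which Proposition~\ref{prop:kir} applies. Summing over $\gamma$ gives the Fourier expansion of $\phi_J$. By \eqref{eq:decay},
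\[
|\Phi_D(g)|=|\det h|^{a}|\phi_J(h)|\ll_AX^{-1/2}\big(X^{1/m}\ell(h)\big)^A .
\]

It remains to check that $\ell(h)\ll\rho(g)$. Let $\xi=(\xi',\xi'')\in F^m\times F^{n-m}$ be non-zero. If $\xi'\ne0$, then $\|\xi u'h\|\ge\|\xi'h\|\ge\ell(h)$. If $\xi'=0$, the first non-zero coordinate of $\xi$ is unchanged by $u'h$, and so $\|\xi u'h\|\ge1$. Since $\ell(h)\ll1$ by \eqref{eq:siegel}, we obtain $\rho(g)\asymp\ell(u'h)\gg\ell(h)$.

\subsection*{Part (2)}
Now $m=n+1$, and $w_D(y)=W_0(y)V(1/(X|\det y|))$ for all $y\in G(\A^S)$. Write $W_S(y)=\int_{Z_+}W_S'(zy)\,dz$ with $W_S'$ smooth and compactly supported modulo $N(F_S)$. For fixed $g$ and $z\in Z_+$ put
\[
J_z(y)=W_S'(y)V\left(\frac{|\det y|}{X|\det zg|}\right)\qquad(y\in G(F_S)).
\]
This is zero unless $|\det zg|\asymp1/X$, which confines $z$ to a set of bounded measure. Since $N\backslash G=N_m\backslash P_m$, Proposition~\ref{prop:kir} gives a bounded family of cusp forms $\phi_z\in\pi_0$ with
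\[
\cW_D(\gamma g)=\int_{Z_+}W_{\phi_z}(\gamma zg)\,dz\qquad(\gamma\in G(F)).
\]
Here $zg$ is embedded in $\GL_{n+1}(\A)$.

For a column $x$ and a row $r$, put $u(x)=\left(\begin{smallmatrix}I_n&x\\0&1\end{smallmatrix}\right)$ and $\bar u(r)=\left(\begin{smallmatrix}I_n&0\\r&1\end{smallmatrix}\right)$. Then $W_\phi(yu(x))=\psi(\e yx)W_\phi(y)$ for $y\in G(\A)$. For a row $a\in(\cO/\fq)^n$, let $T(a)$ be the sum of $\cW_D(\gamma g)$ over the $\gamma\in N(F)\backslash G(F)$ with $\e\gamma g\equiv a\bmod\fq$. For $x\in\prod_{\fp\mid\fq}(\fq^{-1}\cO_\fp/\cO_\fp)^n$, the Fourier expansion of $\phi_z$ gives
\begin{equation}\label{eq:dft}
\sum_aT(a)\psi(ax)=\int_{Z_+}\phi_z\big(zg\,u(x)\big)\,dz\ll1 .
\end{equation}
Parseval's identity gives $\sum_a|T(a)|^2\ll1$. Since $\cP_D(gk)=T(\e k^{-1})$ for $k\in K_\fq$, part (2) follows.

\subsection*{Part (3)}
Here we use Weil's bound. The same source of cancellation appears in the equidistribution of rational points on horospheres \cite{EHL}.

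Let $\varpi$ be an idele that is a uniformizer at each $\fp\mid\fq$ and $1$ elsewhere. View $\chi^*$ as a function of $a=\e g\bmod\fq$. It is a product of local factors. By \eqref{eq:chistar}, the factor at $\fp$ is
\[
\Nm\fp^{-n}\sum_{x\in(\cO/\fp)^n,\ x_n\ne0}t_\fp(x_n)\psi_\fp(ax/\varpi),\qquad t_\fp(c)=\psi_\fp(-c/\varpi)+\frac1{\Nm\fp-1}.
\]
Write $x=c\,k\,{}^t\e$, where $c$ is a unit and $k\in N(\cO_\fp)$ runs over $\Nm\fp^{n-1}$ elements. By \eqref{eq:dft}, it suffices to bound
\[
I=\frac1{\Nm\fq}\sum_{c\in(\cO/\fq)^\times}\prod_{\fp\mid\fq}t_\fp(c)\ \phi\big(zgk\,u(c\,{}^t\e/\varpi)\big),\qquad\phi=\phi_z,
\]
uniformly in $z$ and $k\in K_\fq$. The unipotent element is placed at the primes dividing $\fq$. In the lower right corner we use
\[
\begin{pmatrix}1&c/\varpi\\0&1\end{pmatrix}=\begin{pmatrix}\varpi^{-1}&0\\0&\varpi\end{pmatrix}\begin{pmatrix}1&0\\1/(c\varpi)&1\end{pmatrix}\begin{pmatrix}\varpi&c\\-1/c&0\end{pmatrix}.
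\]
The last factor fixes $\phi$. Up to a value of the central character that does not depend on $c$, the value of $\phi$ in $I$ is therefore $\phi(y\,\bar u(\e/c\varpi))$, where
\[
y=zgk\diag(\varpi^{-1},\dots,\varpi^{-1},\varpi^{-2})\in G(\A),\qquad|\det y|\asymp Q^{n+1}/X .
\]

The function $r\mapsto\phi(y\bar u(r))$ on $\A^n$ is periodic under $F^ny$. So
\[
\phi(y\bar u(r))=\sum_{\zeta\in F^n}a_\zeta\,\psi(ry^{-1}\zeta).
\]
Only those $\zeta$ occur for which the finite part of $y^{-1}\zeta$ lies in a fixed compact group, integral outside $S$. For each such $\zeta$ the sum over $c$ factors over $\fp\mid\fq$. Each factor is a Kloosterman sum plus a term of modulus at most $1$, so it is at most $3\sqrt{\Nm\fp}$ in modulus. Hence $I\ll Q^{-1/2+\epsilon}\sum_\zeta|a_\zeta|$.

A fixed compact subset of $\A^n$ contains $O(1+\ell(y)^{-n})$ points of $F^ny$, because their archimedean parts are $\gg\ell(y)^{1/d}$ apart. By Poisson summation, any translate of a fixed compact set contains $O(|\det y|(1+\ell(y)^{-n}))$ points of $y^{-1}F^n$. Apply Cauchy--Schwarz with a large power of $1+|(y^{-1}\zeta)_\infty|^2$ as weight, and then Parseval's identity. For a fixed differential operator $\mathcal D$ this gives
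\[
\sum_\zeta|a_\zeta|\ll|\det y|^{1/2}\big(1+\ell(y)^{-n/2}\big)\sup_r|\mathcal D\phi(y\bar u(r))| .
\]
Vectors with last coordinate zero show that $\ell(y\bar u(r))\le\ell(y)$. By \eqref{eq:decay}, the supremum is $\ll\min(1,\ell(y)|\det y|^{-1/(n+1)})^{n/2}$. Thus $\sum|a_\zeta|\ll1+|\det y|^{1/2}$, which proves part (3).

\section{Second Moment}\label{sec:second}

We first bound the mean square of a partial sum by its norm in $\cR$, then estimate that norm, and finally express $L_\pi(0)$ through such sums. In the first two lemmas $f$ is smooth and supported in $[-1,\frac m2+\frac14]$, and $r$ is a sufficiently large constant.

\begin{lemma}\label{lem:sieve}
We have $\sum_\pi\omega_\pi|M(\pi)A_f(\pi)|^2\le2\|MA_f\|^2+O\big(Q^{-1/5}\|f\|_{C^r}^2\big)$.
\end{lemma}

\begin{proof}
We may assume that $\|f\|_{C^r}=1$. Put $D=MA_f$ and $Y=Q^{m/2+1/4}$, and let $h_i,x_i$ be attached to $M$ by \eqref{eq:short}. By Lemmas~\ref{lem:spec} and~\ref{lem:flat}, we need only compare $\cP_D$ with $\cP_D^\flat$.

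Suppose that $m\le n$. Then
\[
|\cP_D(g)-\cP_D^\flat(g)|\le\sum_{i,X}|h_i|\sum_{\substack{\gamma\in P'(F)\backslash G(F)\\\rho(\gamma g)<H^3/Q}}|\Phi_{D_X}(\gamma gx_i)| .
\]
In each term $X^{1/m}\rho(\gamma gx_i)\ll H^4Q^{-1/4}$. By Lemma~\ref{lem:cusp}(1), each term is smaller than any prescribed power of $1/Q$.

For given $i$ and $X$ there are $Q^{O(1)}$ non-zero terms. Indeed, by \eqref{eq:supp}, each has a representative $\gamma$ for which $\gamma gx_i$ is an element of $Z_+$ times an element of height $Q^{O(1)}$. Comparing determinants shows that the quotient $\gamma'\gamma^{-1}$ of two such representatives has height $Q^{O(1)}$. Hence $\cP_D-\cP_D^\flat\ll Q^{-n-1}$ uniformly. This suffices, since $[G]$ has finite volume and $\Delta\gg Q^{-n}$.

Suppose that $m=n+1$. By \eqref{eq:short} and \eqref{eq:supp2}, a normalized $g\in\supp\Theta_D$ has $|\det g|\gg1/(YH^n)$. If also $\rho(g)<H^3/Q$, then $\ell_0(g)\le CH^4Y^{1/n}/Q$ for a constant $C$. Let $\mathcal B\subset[G]$ be the set defined by this last inequality. Outside $\mathcal B$ we have $\cP_D=\cP_D^\flat$. By \eqref{eq:siegel}, and because $n\ge2$,
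\[
\vol\mathcal B\ll H^{4n}YQ^{-n}\le H^{4n}Q^{-1/4}.
\]
The set $\mathcal B$ is right $K_\fq$-invariant, and $\cP_D(gk)=\sum_{i,X}h_i\cP_{D_X}(gx_ik)$ for $k\in K_\fq$. Lemma~\ref{lem:cusp}(2) gives
\[
\int_{\mathcal B}|\cP_D|^2\ll\Delta H^2\cL^2\vol\mathcal B\ll\Delta Q^{-1/5}.\qedhere
\]
\end{proof}

The next proof uses Fourier inversion on the logarithmic scale, as in the treatment of smooth sieve weights in \cite[Appendix D]{GT}.

\begin{lemma}\label{lem:moll}
We have $\|MA_f\|\ll\|f\|_{C^r}$.
\end{lemma}

\begin{proof}
Write $f(x)=\int\hat f(t)e^{-itx}dt$, and similarly for $f_0$. Only primes of norm at most $Q^{m+1}$ occur in $MA_f$. For unitary $\alpha_\fp$ we therefore have
\[
MA_f=\iint\hat f(t)\hat f_0(t')\prod_{\Nm\fp\le Q^{m+1}}e^{Z_\fp}\,dt\,dt',\qquad
Z_\fp=\sum_{k\ge1}\frac{\tr\alpha_\fp^k\,\tr\beta_\fp^k}{k\,\Nm\fp^{k/2}}\big(\Nm\fp^{-ikt/\cL}-\Nm\fp^{-ikt'/\cL}\big),
\]
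where the term with $t'$ is omitted if $\fp\mid\fq$. By \eqref{eq:beta} we have $Z_\fp\ll\Nm\fp^{-\eta}$. So the primes dividing the admissible ideal $\fq$ contribute a bounded factor.

The other $Z_\fp$ are independent and uniformly bounded, and have mean zero. So the mean of $|e^{Z_\fp}|^2$ is $1+O(\|Z_\fp\|^2)$. The functions $\tr\alpha_\fp^k$ are orthogonal and bounded by $n$. Hence
\[
\log\Big\|\prod_\fp e^{Z_\fp}\Big\|\le O(1)+O\Bigg(\sum_{\Nm\fp\le Q^{m+1}}\sum_{k\ge1}\frac{|\tr\beta_\fp^k|^2}{k\,\Nm\fp^k}\min\Big(1,\frac{|t-t'|\log\Nm\fp^k}{\cL}\Big)^2\Bigg).
\]
The terms with $\Nm\fp^k>Q^{(m+1)/\eta}$ contribute $O(1)$, by the first bound in \eqref{eq:beta}. By the second, the terms with $y<\log\Nm\fp^k\le2y$ contribute $O(\min(1,|t-t'|y/\cL)^2)$. The sum over dyadic $y\ll\cL$ is $O(\log(2+|t-t'|))$. Thus the product has norm at most $(2+|t-t'|)^{O(1)}$, and Minkowski's inequality finishes the proof.
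\end{proof}

Fix a real smooth function $f_2$ that is supported in $[-1,\frac m2+\frac14]$ and equals $1$ on $[0,\frac m2+\frac15]$. Put $f_{2,t}(x)=f_2(x)e^{-(2+it)x}$.

\begin{lemma}\label{lem:afe}
For every $A$ we have, up to a negligible error,
\[
L_\pi(0)\ll_A\int_\R|A_{f_{2,t}}(\pi)|(1+|t|)^{-A}dt .
\]
\end{lemma}

\begin{proof}
Without the Ramanujan conjecture, $\cG_\pi$ may have poles with $\Re s>0$. We cancel them first. Let $p(s)$ be the product of $l(s)/l(0)$ over those $l$ in \eqref{eq:gamma} that have a zero of real part greater than $1/\cL$. For these $l$ we have $|l(0)|\gg1/\cL$. For the others, $|l(s)|\gg1/\cL$ when $\Re s\ge2/\cL$. Every $l'$ is bounded in fixed vertical strips. It follows that $p(-s)$ and $p(s)\cG_\pi(s)$ are holomorphic and
\[
\ll(1+\cL|s|)^{O(1)}(\nu_\pi+|s|)^{mnd\Re s}\qquad\text{for }2/\cL\le\Re s\ll1 .
\]

Let $h$ be smooth, supported in $[\frac m2-\frac18,\frac m2+\frac18]$, and of integral one. The residue theorem and \eqref{eq:fe} give
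\[
L_\pi(0)=\frac1{2\pi i}\int_{(2)}\Big(L_\pi(s)p(-s)\tilde h(s)+\varepsilon_\pi\overline{L_\pi(\bar s)}\,p(s)\cG_\pi(s)C_\pi^s\tilde h(-s)\Big)\frac{ds}s .
\]
In particular $L_\pi(0)\ll(Q\nu_\pi)^{O(1)}$, which is negligible if $\nu_\pi>Q$. Assume that $\nu_\pi\le Q$.

Both $\tilde h(s)$ and $C_\pi^s\tilde h(-s)$ are $\ll_AQ^{(m/2+1/8)\Re s}(1+\cL|s|)^{-A}$. In both Dirichlet series insert $1=f_2+(1-f_2)$, evaluated at $\log\Nm\fa/\cL$. The part with $1-f_2$ is supported on $\Nm\fa\ge Q^{m/2+1/5}$, and moving the contour far to the right shows that it is negligible. In the part with $f_2$, move the contour to $s=(2+it)/\cL$. The two sums become $A_{f_{2,t}}(\pi)$ and the conjugate of $A_{f_{2,-t}}(\pi)$. The other factors are $O_A((1+|t|)^{-A})$, and $|ds/s|\le dt$.
\end{proof}

Since $\|f_{2,t}\|_{C^r}\ll(1+|t|)^r$, the three lemmas and \eqref{eq:shortsieve} give, for large $A$,
\[
\sum_\pi\omega_\pi|L_\pi(0)M(\pi)|^2\ll1+\int_\R(1+|t|)^{-A}\sum_\pi\omega_\pi|M(\pi)A_{f_{2,t}}(\pi)|^2dt\ll1 .
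\]
This is \eqref{eq:second}.

\section{Proof of Lemma~\ref{lem:weights}}\label{sec:weights}

By \eqref{eq:shortsieve} we can choose $T$ so that the $\pi$ with $\nu_\pi>T$ have total weight at most $c_0/2$. Assume from now on that $\nu_\pi\le T$. Let
\[
\Xi(s)=\exp\Bigg(\sum_{\fp\nmid\fq}\sum_{k\ge1}\frac{|\tr\alpha_\fp^k(\pi)|^2}{k\,\Nm\fp^{k(1+s)}}\Bigg)=\sum_\fa\frac{a(\fa)}{\Nm\fa^s}.
\]
This is $L(1+s,\pi\times\tilde\pi)$ without its factors at $S$ and $\fq$. Let $r_\pi$ be its residue at $s=0$. We first show that
\begin{equation}\label{eq:omega}
\omega_\pi r_\pi\ll Q^{-n}.
\end{equation}
We may assume that $\omega_\pi\ne0$. Put $\phi=\cP_1^\pi/\|\cP_1^\pi\|$. By \eqref{eq:unfold} we have $\omega_\pi\le\Delta\int_{\supp W_S}|W_\phi|^2$.

Let $\Psi_S\ge0$ be a fixed Schwartz function on $F_S^n$ that is at least $1$ near $\e\Omega$. Let $\Psi$ be its product with the indicator function of the integral vectors congruent to $\e$ modulo $\fq$ at the other places. By \cite[\S4]{JS}, the integral
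\[
\int_{N(\A)\backslash G(\A)}|W_\phi(g)|^2\Psi(\e g)|\det g|^{1+s}dg
\]
converges for $s>0$ and has a simple pole at $s=0$. The residue is a fixed constant times $\|\phi\|^2\int\Psi$, which is $O(Q^{-n})$. The integral is a product of three factors. The primes $\fp\nmid\fq$ give $\Xi(s)$, the primes dividing $\fq$ give at least $\Delta$, and the places in $S$ give $\gg\int_{\supp W_S}|W_\phi|^2$. Letting $s\to0^+$ proves \eqref{eq:omega}.

It remains to prove that $r_\pi\gg1$ outside a set of small weight. Put $x_\fp=|\tr\alpha_\fp(\pi)|^2$ for $\fp\nmid\fq$. As $\pi$ is unitary, $x_\fp-1$ is the value at $\pi$ of
\[
(e_1e_{n-1}e_n^{-1}-1)(\alpha_\fp)=s_{(1,0,\dots,0,-1)}(\alpha_\fp).
\]
A linear combination of these elements, with $\Nm\fp\le Q^\theta$ and coefficients $|c_\fp|\le1$, is $H$-short. So \eqref{eq:shortsieve} gives
\begin{equation}\label{eq:var}
\sum_\pi\omega_\pi\Big|\sum_\fp c_\fp(x_\fp-1)\Big|^2\le\sum_\fp|c_\fp|^2 .
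\end{equation}
Put $y=\theta\cL$, and define, with sums over $\fp\nmid\fq$,
\[
U_1(s)=\sum_{\log\Nm\fp\le y/2}\frac{x_\fp}{\Nm\fp^{1+s}},\qquad U_2(s)=\sum_{y/2<\log\Nm\fp\le y}\frac{x_\fp}{\Nm\fp^{1+s}}.
\]
If every $x_\fp$ were $1$, Mertens' estimates and the admissibility of $\fq$ would give $U_1(0)=\log\cL+O(1)$, $-U_1'(0)\le y/2+O(1)$ and $U_2(0)=\log2+o(1)$. By \eqref{eq:var}, the mean square deviations from these values are $O(1)$, $O(1)$ and $o(1)$. So for a large constant $C_1$, and outside a set of weight at most $c_0/2$,
\begin{equation}\label{eq:good}
U_1(0)\ge\log\cL-C_1,\qquad-U_1'(0)\le y,\qquad U_2(0)\ge\tfrac12 .
\end{equation}

Let $\pi$ satisfy \eqref{eq:good}. The Dirichlet series $e^{U_1(s)}$ has non-negative coefficients, of total mass at least $e^{-C_1}\cL$. The mean of $\log\Nm\fa$ with respect to these coefficients is $-U_1'(0)\le y$. So at least half of the mass lies on $\log\Nm\fa\le2y$. For every $j\ge1$ the coefficients of $\Xi$ dominate those of $e^{U_1}U_2^j/j!$. Hence
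\begin{equation}\label{eq:lower}
\sum_{jy/2\le\log\Nm\fa\le(j+2)y}a(\fa)\ge\frac{e^{-C_1}\cL}{2^{j+1}j!}.
\end{equation}

The conductor of $\pi\times\tilde\pi$ is $Q^{O(1)}$ by \cite{BH}. The functional equation and the Phragm\'en--Lindel\"of principle therefore give $\Xi(s)\ll(Q|s|)^{C_2}$ on $\Re s=-\frac12$, for a constant $C_2$. Fix $j$ with $j\theta/2>2C_2+2$. Fix also a smooth $h\ge0$, compactly supported in $(2C_2+2,\infty)$, that is at least $1$ on $[j\theta/2,(j+2)\theta]$. Shifting the contour to $\Re s=-\frac12$ gives
\[
\sum_\fa a(\fa)h\left(\frac{\log\Nm\fa}{\cL}\right)=\frac{\cL}{2\pi i}\int_{(2)}\Xi(s)\tilde h(s)\,ds=r_\pi\cL\int h+O(1).
\]
Comparison with \eqref{eq:lower} gives $r_\pi\gg e^{-C_1}$ for large $Q$. By \eqref{eq:omega} we conclude that $\omega_\pi\le C_0Q^{-n}$ for a constant $C_0$, which proves Lemma~\ref{lem:weights}.

\begin{thebibliography}{99}

\bibitem{BaMu} {\sc R.~Balasubramanian and V.~K. Murty}, {\em Zeros of Dirichlet $L$-functions}, Ann. Sci. \'Ecole Norm. Sup., 25 (1992), pp.~567--615.

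\bibitem{B1} {\sc V.~Blomer}, {\em Period integrals and Rankin--Selberg $L$-functions on $\GL(n)$}, Geom. Funct. Anal., 22 (2012), pp.~608--620.

\bibitem{B2} {\sc V.~Blomer}, {\em Density theorems for $\GL(n)$}, Invent. Math., 232 (2023), pp.~783--811.

\bibitem{BFKMMS} {\sc V.~Blomer, \'E.~Fouvry, E.~Kowalski, P.~Michel, D.~Mili\'cevi\'c, and W.~Sawin}, {\em The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc., 282 (2023).

\bibitem{BrMi} {\sc F.~Brumley and D.~Mili\'cevi\'c}, {\em Counting cusp forms by analytic conductor}, arXiv:1805.00633.

\bibitem{BH} {\sc C.~J. Bushnell and G.~Henniart}, {\em An upper bound on conductors for pairs}, J. Number Theory, 65 (1997), pp.~183--196.

\bibitem{Cog} {\sc J.~W. Cogdell}, {\em Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, in Lectures on automorphic $L$-functions, Fields Inst. Monogr. 20, Amer. Math. Soc., 2004.

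\bibitem{CPS} {\sc J.~W. Cogdell and I.~I. Piatetski-Shapiro}, {\em Converse theorems for $\GL_n$}, Publ. Math. IH\'ES, 79 (1994), pp.~157--214.

\bibitem{DJN} {\sc J.~Dobrowolski, S.~Jana, and R.~Nunes}, {\em Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.

\bibitem{EHL} {\sc D.~El-Baz, B.~Huang, and M.~Lee}, {\em Effective joint equidistribution of primitive rational points on expanding horospheres}, J. Eur. Math. Soc., 25 (2023).

\bibitem{GS} {\sc S.~Gelbart and F.~Shahidi}, {\em Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc., 14 (2001), pp.~79--107.

\bibitem{GK} {\sc I.~M. Gelfand and D.~A. Kazhdan}, {\em Representations of the group $\GL(n,K)$ where $K$ is a local field}, in Lie groups and their representations, Halsted, 1975, pp.~95--118.

\bibitem{GT} {\sc B.~Green and T.~Tao}, {\em Linear equations in primes}, Ann. of Math., 171 (2010), pp.~1753--1850.

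\bibitem{HT} {\sc A.~Hamieh and N.~Tanabe}, {\em Non-vanishing of Rankin--Selberg convolutions for Hilbert modular forms}, arXiv:1806.04749.

\bibitem{HLX} {\sc B.~Huang, S.~Liu, and Z.~Xu}, {\em Mollification and non-vanishing of automorphic $L$-functions on $\GL(3)$}, arXiv:1704.00314.

\bibitem{IS} {\sc H.~Iwaniec and P.~Sarnak}, {\em Dirichlet $L$-functions at the central point}, in Number theory in progress, Vol.~2, de Gruyter, 1999, pp.~941--952.

\bibitem{J} {\sc H.~Jacquet}, {\em Distinction by the quasi-split unitary group}, Israel J. Math., 178 (2010), pp.~269--324.

\bibitem{JPSS} {\sc H.~Jacquet, I.~I. Piatetski-Shapiro, and J.~Shalika}, {\em Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann., 256 (1981), pp.~199--214.

\bibitem{JS} {\sc H.~Jacquet and J.~Shalika}, {\em On Euler products and the classification of automorphic representations I}, Amer. J. Math., 103 (1981), pp.~499--558.

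\bibitem{Jana} {\sc S.~Jana}, {\em The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, arXiv:2012.07817.

\bibitem{JN1} {\sc S.~Jana and R.~Nunes}, {\em Spectral reciprocity for $\GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.

\bibitem{JN2} {\sc S.~Jana and R.~Nunes}, {\em Moments of $L$-functions via a relative trace formula}, arXiv:2309.06461.

\bibitem{Kem} {\sc A.~Kemarsky}, {\em A note on the Kirillov model for representations of $\GL_n(\mathbb C)$}, C. R. Math. Acad. Sci. Paris, 353 (2015), pp.~579--582.

\bibitem{KM} {\sc E.~Kowalski and P.~Michel}, {\em The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J., 100 (1999), pp.~503--542.

\bibitem{KMV} {\sc E.~Kowalski, P.~Michel, and J.~VanderKam}, {\em Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J., 114 (2002), pp.~123--191.

\bibitem{LM} {\sc S.-C. Liu and R.~Masri}, {\em Nonvanishing of Rankin--Selberg $L$-functions for Hilbert modular forms}, Ramanujan J., 34 (2014), pp.~227--236.

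\bibitem{LRS} {\sc W.~Luo, Z.~Rudnick, and P.~Sarnak}, {\em On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math., 66, Part 2 (1999), pp.~301--310.

\bibitem{Mi} {\sc M.~Miyauchi}, {\em Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan, 66 (2014), pp.~17--24.

\bibitem{MW} {\sc C.~M{\oe}glin and J.-L. Waldspurger}, {\em Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, Cambridge Univ. Press, 1995.

\bibitem{Sh} {\sc T.~Shintani}, {\em On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $\mathfrak P$-adic fields}, Proc. Japan Acad., 52 (1976), pp.~180--182.

\bibitem{WS} {\sc H.~Wang and S.~Wang}, {\em Non-vanishing of central $\GL_3$ $L$-values in the level aspect}, arXiv:2611.17891.

\bibitem{WX} {\sc H.~Wang and X.~Wang}, {\em Second moments and non-vanishing of Rankin--Selberg $L$-functions in the weight aspect}, arXiv:2611.41521.

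\bibitem{Yang} {\sc L.~Yang}, {\em Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2309.07534.

\end{thebibliography}

\end{document}
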